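# On the diagonal interface in the Ising model on $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that in high dimensions the Ising interface orthogonal to $(1,\dots,1)$ is rigid, from zero temperature up to within a logarithmic factor of the critical temperature. In detail:

Put $\ell(x)=x_1+\dots+x_d$, and let $\mu$ be the Ising measure at inverse temperature $\beta$ in a cylinder with boundary spins $\operatorname{sgn}\ell$.

**Theorem.** *There are constants $C,c>0$ such that if $d$ is large and $C\log d/d\le\beta\le\infty$, then, whatever the width of the cylinder,*
$$\mu(\sigma_x\ne\operatorname{sgn}\ell(x))\le e^{-cd\min\{\beta,1\}}\qquad\text{whenever }\ell(x)\ne0 .$$

Moreover the height of the interface has exponential tails, and for finite $\beta$ the Wulff crystal has a facet orthogonal to $(1,\dots,1)$. The interface is held in place by entropy rather than energy.

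## 1 Introduction

The Ising model gives each site of $\mathbb Z^d$ a spin $\pm1$ and favors agreement between neighbors. At low temperature it has a plus phase and a minus phase, and suitable boundary conditions force the two to meet along an interface. The question is whether this interface stays put as the system grows. See [FV] for background. Our conventions are collected at the end of this section.

For finite $D\subset\mathbb Z^d$ and boundary spins $\xi$, the *Ising measure* on $D$ gives $\sigma\in\{\pm1\}^D$ (extended by $\xi$) probability
$$\exp\Big(\beta\sum\sigma_x\sigma_y\Big)\Big/Z_D^\xi ,$$
where the sum is over edges meeting $D$. At $\beta=\infty$ it is uniform on the maximizers of the sum.

Dobrushin [Do] proved that for $d\ge3$ and large $\beta$ an interface orthogonal to a coordinate axis is rigid. Van Beijeren [vB] gave a second proof, and Jiang and Lang [JL] recently showed that for $d\ge4$ this interface has no roughening transition. The Wulff crystal has corresponding facets at low temperature [BEF].

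Tilted interfaces are less well understood. For $d=3$ they converge to the Gaussian free field, both at zero temperature [Ke] and, by recent work of Laslier and Lubetzky [LL], at low temperature on the torus. In higher dimensions they are expected to be localized (see [Sh] for the corresponding height functions). Reflection arguments treat interfaces along a mirror of the lattice, such as $x_1=x_2$ [MM]. Adhikari, Gheissari and Peled [AGP] treat low-temperature height functions whose slope vanishes in two coordinate directions. In these cases a local deformation of a ground state costs energy.

The direction $(1,\dots,1)$ is at the opposite extreme. Its ground states are all the monotone surfaces, which are the higher-dimensional rhombus tilings of [LMN, La]. There are exponentially many of them, and rigidity is already in question at $\beta=\infty$.

A passing remark in [Co, §1.1.2] lists this interface among those known to be rigid for $d\ge4$ at low temperature. We know of no proof of that statement. The hyperplane in question is not a mirror of the lattice, so the arguments of [vB, MM] do not apply, and [LO] describes the tilted problem in higher dimensions as open. Here we settle the diagonal case for large $d$.

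Call $\ell(x)=\sum x_i$ the *level* of $x$, and set
$$L=\{x:\ell(x)=0\},\qquad \eta=\operatorname{sgn}\ell,\qquad \pi(x)=(x_1,\dots,x_{d-1}),\qquad Q_n=\{-n,\dots,n\}^{d-1}.$$
Our cylinder is
$$\Lambda=\pi^{-1}(Q_n)\cup\big(L\cap\pi^{-1}(Q_{n+1})\big),\qquad \Lambda_m=\{x\in\Lambda:|\ell(x)|\le m\}.$$
The extra sites of $L$ ensure that $\eta\ne0$ on the outer boundary of $\Lambda_m$. Let $\mu_{n,m}$ be the Ising measure on $\Lambda_m$ with boundary spins $\eta$, and write $\mu_n(\cdot)=\limsup_{m\to\infty}\mu_{n,m}(\cdot)$. The *interface* $\sigma^\circ$ is what remains of $\sigma$ when its finite bubbles are erased (Section 2.2). Put
$$\kappa=d\min\{\beta,1\}.$$

**Theorem 1.1.** *There are constants $C,c,d_0>0$ such that for $d\ge d_0$, $C\log d/d\le\beta\le\infty$, all $n$ and all $x\notin L$,*
$$\mu_n(\sigma_x\ne\eta(x))\le e^{-c\kappa}\qquad\text{and}\qquad\mu_n(\sigma^\circ_x\ne\eta(x))\le e^{-c\kappa|\ell(x)|}.$$

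Taking limits and averaging over translations by $L$ gives an $L$-invariant Gibbs state whose magnetization is near $-1$ on all negative levels and near $+1$ on all positive ones. Since the Gibbs state is unique for $\beta<1/(2d)$, the range of $\beta$ is best possible up to a factor $O(\log d)$. At $\beta=\infty$ the theorem says that uniformly random monotone surfaces are flat in high dimensions. We prove nothing about small $d$.

Rigidity says more than bounded fluctuations, and the difference is visible in the shape of a crystal.

**Theorem 1.2.** *For $d$ and $\beta<\infty$ as in Theorem 1.1, the surface tension is not differentiable at $(1,\dots,1)$, and the Wulff crystal has a $(d-1)$-dimensional facet with this normal.*

The mechanism is that if the negative levels are minus and the positive levels plus, then the spins on $L$ are free. Raising part of the interface loses some of this freedom along the resulting step.

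To exploit this we use the Peierls argument that Galvin and Kahn [GK], building on Sapozhenko [Sa], devised for the hard-core model. One shifts the inside of a contour, which frees some sites, and spreads the weight of the configuration over the possible outcomes. There are too many contours for a union bound, so they are grouped by means of two successive approximations. Later developments of this method include [Pe, FS, PS]. Hadas and Peled [HP] recently reached activity $O(\log d/d)$ in the hard-core model by a different route, using entropy and reflection positivity.

Two parts of [GK] have to be replaced. Its first approximation uses 4-cycles, and the graph between two consecutive levels has none, so we use an eigenvalue count instead. Also, our contours are defined by a minimization, which guarantees that approximating a contour cannot make it cheaper. The second approximation is a version of the greedy procedures of [KW, Sa, GK]. Shifting regions vertically goes back to [Do].

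*Usage.* Distances are graph distances. A set is *$r$-linked* if it becomes connected when points at distance at most $r$ are joined. A set of sites is *separated* if its points are more than 20 apart. A *net* of $A$ is a maximal separated subset of $A$, and $\|A\|$ is the largest size of a separated subset.

The sites $x+e_i$ are *above* $x$, and the sites $x-e_i$ are *below* it. Points of $\mathbb Z^{d-1}$ are *columns*, a site $x$ lies *over* $\pi(x)$, and edges in direction $e_d$ are *vertical*. An edge is *broken* for $\sigma$ if its ends have different values. We write $\partial\sigma$ for the set of broken edges and $V(\sigma)$ for the set of their ends, and use the same notation for sets via their indicators. An *inversion* is an edge with $+$ at its lower end and $-$ at its upper end.

In Section 2 all implied constants are absolute. We choose $C$ after them and then take $d$ large. In particular $\kappa\ge C\log d$, and a ball of bounded radius $r$ has at most $d^{r+1}$ sites.

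## 2 Proof of Theorem 1.1

### 2.1 Preliminaries

We use three known results.

**Lemma 2.1** (see [GK, Lemma 2.1]). *In a graph of maximum degree at most $D$, at most $(eD)^k$ connected sets of size $k$ contain a given vertex.*

So for bounded $r$ there are $d^{O(k)}$ $r$-linked sets of size $k$ containing a given site. Note also that if $A$ is connected and lies within distance $r$ of $A'\subseteq A$, then $A'$ is $(2r+1)$-linked.

**Lemma 2.2** (Finner [Fi]). *Let $f_1,\dots,f_p\ge0$ be functions of independent random variables, each variable being used by at most $D$ of the functions, where $D\ge1$. Then $\mathbb E\prod f_i\le\prod(\mathbb Ef_i^D)^{1/D}$.*

For the next lemma, "polymers" $S$ carry weights $w(S)$ and a reflexive, symmetric relation of incompatibility. For a finite set $\mathcal P$ of polymers, $\Xi(\mathcal P)$ is the sum of $\prod w(S)$ over the pairwise compatible subsets of $\mathcal P$. A *cluster* is a finite set of polymers with connected incompatibility graph.

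**Lemma 2.3** (Kotecký and Preiss [KP]). *Suppose $A,G\ge0$ satisfy, for every $S$,*
$$\sum_{S'\text{ incompatible with }S}|w(S')|e^{A(S')+G(S')}\le A(S).$$
*Then $\log\Xi(\mathcal P)=\sum_{\Gamma\subseteq\mathcal P}\Phi(\Gamma)$, summed over clusters, where $\Phi(\Gamma)$ depends only on the weights and incompatibilities within $\Gamma$. Moreover*
$$\sum_\Gamma|\Phi(\Gamma)|\exp\Big(\sum_{S'\in\Gamma}G(S')\Big)\le A(S),$$
*summed over the clusters having a member incompatible with $S$.*

For us a *polymer* is a finite nonempty $S\subset\mathbb Z^d$ with $V(S)$ connected. Its weight is $w(S)=e^{-2\beta|\partial S|}$, and its *support* $\bar S$ is the set of sites within distance 1 of $V(S)$. Polymers $S,S'$ are incompatible if $\bar S'$ meets $V(S)$.

Every square (4-cycle) contains an even number of broken edges. So each site of $\bar S$ has at least $d$ edges of $\partial S$ within distance 3, and
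$$\|\bar S\|\le|\partial S|/d. \tag{1}$$
Also $|\partial S|\ge2d$.

The following bound is essentially that of [LM, BB]. Our notion of connectivity is different, so we prove it in Section 2.9.

**Lemma 2.4.** *There are $d^{O(k/d)}$ polymers $S$ with $|\partial S|=k$ whose support contains a given site.*

If $x\in S$, then $V(S)$ meets the ray from $x$ in direction $e_1$ within distance $2|\partial S|$ of $x$. Since $\beta\ge\kappa/d$, summing over $k\ge2d$ gives
$$\sum_{S:\ x\in S\cup\bar S}w(S)\,e^{(\kappa+1)|\partial S|/d}\le e^{-\kappa}. \tag{2}$$

### 2.2 Bubbles

Let $\xi_0$ be $+$ where $\ell\ge0$ and $-$ elsewhere. A *configuration* is a $\sigma:\mathbb Z^d\to\{\pm1\}$ that differs from $\xi_0$ on a finite subset of $\Lambda$. It is a *surface* if $V(\sigma)$ is connected.

Write $\operatorname{inv}(\sigma)$ for the number of inversions. Summing increments along lines shows that the number of broken edges over $Q_{n+4}$ is $2\operatorname{inv}(\sigma)$ plus a constant.

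We will twice use the following observation.

$(*)$ *If $\sigma=\eta$ off $L$ over a connected set $Y$ of columns, then the sites of $L$ over $Y$ lie in one component of $V(\sigma)$.*

Indeed each such site is an end of a vertical broken edge. Two of them in adjacent columns have a common upper neighbor and a common lower neighbor in those columns. These two neighbors have opposite spins, so one of them is in $V(\sigma)$.

Let $\sigma$ be drawn from $\mu_{n,m}$. By $(*)$, all broken edges that miss $\Lambda_m$ belong to one component of $V(\sigma)$, and the other components are finite. The broken edges of a finite component meet every square evenly, so they form $\partial S$ for a polymer $S$. As the complement of $\Lambda_m$ is connected, $S\subseteq\Lambda_m$.

These polymers are the *bubbles* of $\sigma$, and flipping each of them in turn produces the surface $\sigma^\circ$. Given $\sigma^\circ$, the bubbles form a compatible family of polymers in $\Lambda_m$ whose supports avoid $V(\sigma^\circ)$, chosen with probability proportional to $\prod w(S)$. In particular,
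$$\text{given }\sigma^\circ,\text{ distinct }S_1,\dots,S_p\text{ are all bubbles with probability at most }\textstyle\prod w(S_i). \tag{3}$$

By (2), Lemma 2.3 applies with $A(S)=|\partial S|/d$ and $G=\kappa A$. The support of a cluster is the union of the supports of its members, and is connected. Let $\bar\varphi(K)$ be the sum of $|\Phi(\Gamma)|$ over all clusters with support $K$. Taking $S=\{x\}$ in the lemma and using (1),
$$\sum_{K\ni x}\bar\varphi(K)e^{\kappa\|K\|}\le2. \tag{4}$$
Let $\varphi(K)$ be the sum of $\Phi(\Gamma)$ over clusters of polymers in $\Lambda$ with support $K$. As $m\to\infty$, the law of $\sigma^\circ$ converges to the law on surfaces proportional to
$$e^{-4\beta\operatorname{inv}(\sigma)}\exp\Big(-\sum_{K\cap V(\sigma)\ne\emptyset}\varphi(K)\Big). \tag{5}$$

This follows by dominated convergence, as we now check. Let $\alpha\le4e^{-\kappa}$ be the sum of $\bar\varphi(K)$ over the $K$ meeting a given edge; by symmetry it does not depend on the edge. The cluster sum in (5), or its analogue for finite $m$, is at most $2\alpha\operatorname{inv}(\sigma)+O_n(1)$ in absolute value. So the weights are at most $O_n(1)e^{-\beta|\partial S|}$, where $S=\{\sigma\ne\xi_0\}$. As $\sigma$ is a surface, each component of $V(S)$ comes within distance 1 of the finite set $V(\xi_0)\cap\pi^{-1}(Q_{n+3})$. Lemma 2.4 now shows that these bounds are summable.

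Next we make the cluster terms positive, by a standard device (cf. [DKS]). Let $n_\sigma(K)$ be the number of broken edges over $Q_{n+4}$ that meet $K$, and define
$$\log(1+z_\sigma(K))=\bar\varphi(K)\,n_\sigma(K)-\varphi(K)\mathbf 1[n_\sigma(K)\ge1].$$
The right side lies between $0$ and $4d|K|\bar\varphi(K)$. Put $\bar z(K)=8d|K|\bar\varphi(K)$. Since $|K|\le d^{21}\|K\|$, (4) gives
$$0\le z_\sigma(K)\le\bar z(K),\qquad\sum_{K\ni x}\bar z(K)e^{\kappa\|K\|/2}\le d^{-21}. \tag{6}$$

With $\theta=e^{-4\beta-2\alpha}$, the weight (5) is proportional to $\theta^{\operatorname{inv}(\sigma)}\prod_K(1+z_\sigma(K))$. It is therefore the marginal of the law $\Pr$ on pairs $\omega=(\sigma,\mathcal D)$, where $\sigma$ is a surface and $\mathcal D$ is a finite family of sets, given by the weights
$$w(\omega)=\theta^{\operatorname{inv}(\sigma)}\prod_{K\in\mathcal D}z_\sigma(K).$$
The members of $\mathcal D$ are *decorations*. We consider only $\omega$ with $w(\omega)>0$, so each decoration is connected and meets $V(\sigma)$.

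When $\beta=\infty$, the ground states are the finitely many configurations without inversions. They have no bubbles, and we take $\theta=0$ and $\mathcal D=\emptyset$. In all cases $\theta\le e^{-4\kappa/d}$.

### 2.3 Profiles

A *profile* is a function $\rho:\mathbb Z^d\to\{-1,0,1\}$ that differs from $\eta$ at finitely many sites. It *fits* $\sigma$ if $\rho(x)\in\{0,\sigma_x\}$ for all $x$. One should think of its zeros as the sites whose spins are free.

An edge $xy$, with $y$ above $x$, is *loose* if $\rho(x)\ge0\ge\rho(y)$, and *steep* if $\rho(x)=-1$ and $\rho(y)=1$. In either case it is *singular*, and otherwise it is *regular*. Equivalently,
$$xy\text{ is singular}\iff\mathbf 1[\rho(x)\ge0]\ne\mathbf 1[\rho(y)=1]. \tag{7}$$
The profile $\eta$ has no singular edges. If $\rho$ fits $\sigma$, then every inversion is loose, and every regular broken edge has a zero at one end.

Let $I(\rho)$ and $J(\rho)$ be the numbers of loose and steep edges. For each edge,
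$$\mathbf 1[\text{loose}]-\mathbf 1[\text{steep}]=\mathbf 1[\rho(x)\ge0]+\mathbf 1[\rho(y)\le0]-1 .$$
Subtracting the same identity for $\eta$ and summing over edges gives
$$\sum_x\big(\mathbf 1[\rho(x)=0]-\mathbf 1[\eta(x)=0]\big)=\frac{I(\rho)-J(\rho)}d. \tag{8}$$
Thus steep edges cost entropy. Loose edges add entropy, but we will see that they cost more in energy.

For each surface $\sigma$ we fix a profile $\rho=\rho_\sigma$ that fits $\sigma$, equals $\eta$ off $\Lambda$, and subject to this has *as few singular edges as possible*.

**Proposition 2.5.**

*(a) $\rho=\eta$ off $\pi^{-1}(Q_n)$. So every singular edge meets $\pi^{-1}(Q_n)$, and a site outside this set is on at most one singular edge.*

*(b) If $\sigma_x=+$, at most $d/2$ of the edges below $x$ are singular. If $\sigma_x=-$, the same holds for the edges above $x$.*

*(c) Every singular edge has an end in $V(\sigma)$.*

*Proof.* Suppose $x\in\Lambda$ and $\sigma_x=+$. By (7), switching $\rho(x)$ between $0$ and $1$ reverses the status of every edge below $x$ and of no other edge. With the symmetric statement, this gives (b) for $x\in\Lambda$.

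If $x\in\Lambda\setminus\pi^{-1}(Q_n)$ had $\rho(x)=1$, at least $d-1$ edges below $x$ would be steep, and similarly for $\rho(x)=-1$. This proves (a), and hence (b) for all $x$.

For (c), let $xy$ be singular and unbroken, with $y$ above $x$ and, say, both spins $+$. Then $\rho(y)=0$. If $y\notin V(\sigma)$, all edges below $y$ are loose, contrary to (b). ∎

### 2.4 Contours

Fix a column $y_0$, and a finite set $\mathcal Y$ of columns that is either empty or is connected and contains $y_0$. (A nonempty $\mathcal Y$ is needed only in Section 3.)

Given $\omega$, we *mark* the ends of the singular edges of $\rho$, the sites of the decorations, and the lowest site of $V(\sigma)$ in each column of $\mathcal Y$. A column is marked if it contains a marked site.

Over an unmarked column $y$, (7) forces $\rho=\operatorname{sgn}(\ell-h(y))$ for some *height* $h(y)$, and adjacent unmarked columns have the same height. Put $h=0$ on marked columns. Then $h$ vanishes off $Q_n$.

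Let $B_1,B_2,\dots$ be the maximal 300-linked sets of marked columns. No square of $\mathbb Z^{d-1}$ meets two of them. So the increments of $h$ on the edges meeting $B_i$, together with zero increments elsewhere, sum to zero around every square. They are therefore the increments of a function $h_i$ that vanishes off $Q_n$, and $h=\sum h_i$.

The *contour* $B$ is the union of those $B_i$ that meet both of the rays $\{y_0\pm je_1:j\ge0\}$. Note that $\mathcal Y\subseteq B$. Let $h_B$ be the sum of the corresponding $h_i$. Let $Y_i$ be the set of columns within distance 150 of $B_i$, and let $Y$ be the union of the $Y_i$ with $B_i\subseteq B$. The $Y_i$ are connected and pairwise disjoint.

If $B_j\not\subseteq B$, then $B_j$ misses one of the two rays, so $h_j$ vanishes on that ray. Each $Y_i\subseteq Y$ meets the ray and misses $B_j$, so $h_j$ vanishes on $Y$ as well. Hence
$$h=h_B\quad\text{on }Y\cup\{y_0\}. \tag{9}$$

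We may thus define a profile $\rho^B$ that equals $\rho$ over $Y$ and equals $\operatorname{sgn}(\ell-h_B(y))$ over each $y\notin B$. Its singular edges are exactly those of $\rho$ over $B$, and it equals $\eta$ off $\pi^{-1}(Q_n)$.

Finally, fix a net $\mathcal N=\mathcal N(\omega)$ of the set of marked sites over $B$, and put $N=|\mathcal N|$. This is our measure of the size of the contour.

### 2.5 To prove

**Proposition 2.6.** *There is an absolute $c'>0$ such that $\Pr(N\ge s)\le\exp(\kappa|\mathcal Y|-c'\kappa s)$ for all $s\ge1$.*

**Lemma 2.7.**

*(a) There are $d^{O(N)}$ possibilities for a net $\mathcal N(\omega)$ of size $N$.*

*(b) If $x\notin L$ lies over $y_0$ and $\sigma_x\ne\eta(x)$, then $N\ge1$ and $|\ell(x)|=O(N)$.*

With $\mathcal Y=\emptyset$ and $y_0=\pi(x)$, Proposition 2.6 and Lemma 2.7(b) give the second bound in Theorem 1.1. The first follows, since by (2) and (3) the site $x$ lies in a bubble with probability at most $e^{-\kappa}$.

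As in [GK], we prove Proposition 2.6 by exhibiting a flow $\nu(\omega,\omega')\ge0$ with $\sum_{\omega'}\nu(\omega,\omega')=1$ for each $\omega$ with $N\ge1$, and
$$\sum_{\omega:\,N(\omega)\ge s}\frac{w(\omega)}{w(\omega')}\,\nu(\omega,\omega')\le\exp(\kappa|\mathcal Y|-c'\kappa s)\qquad\text{for all }\omega'. \tag{10}$$
Multiplying (10) by $w(\omega')$ and summing over $\omega'$ gives the proposition.

### 2.6 Topology

This section proves Lemma 2.7. For $B_i\subseteq B$, let $\mathcal N_i$ be the part of $\mathcal N$ over $B_i$, and let $N_i=|\mathcal N_i|$. Let $E_i$ be the finite set of broken edges lying over $Y_i$. Let $\Sigma_i$ consist of the ends of these edges and the marked sites over $B_i$.

*Step 1: $\Sigma_i$ is connected.* Let $U$ be a component of the set of ends of $E_i$. Its edges meet each square over $Y_i$ evenly. Summing over the squares between two adjacent columns shows that the number of vertical edges of $U$ has the same parity in all columns of $Y_i$.

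An unmarked column has exactly one vertical broken edge, and one end of this edge is the zero of the column. So there is a single component $U_0$ of odd parity, and it contains the zero of every unmarked column of $Y_i$.

An edge of $E_i$ between unmarked columns has such a zero as an end. So any other component lies over columns within distance 1 of $B_i$. It would then be a finite component of $V(\sigma)$, which is impossible. The marked sites over $B_i$ are joined to $U_0$ by Proposition 2.5(c) and the fact that decorations are connected and meet $V(\sigma)$.

*Step 2: $\Sigma_i$ lies within distance 441 of a set $\mathcal N_i^*$ with $\mathcal N_i\subseteq\mathcal N_i^*\subseteq\Sigma_i$ and $|\mathcal N_i^*|=O(N_i)$.* Let $P$ be a maximal subset of $\pi(\mathcal N_i)$ whose points are more than 40 apart. Form $\mathcal N_i^*$ by adding to $\mathcal N_i$ the ends of all vertical broken edges over $P$.

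A column with $j$ vertical inversions has $2j+1$ vertical broken edges. Ends of inversions are marked, and each point of $\mathcal N_i$ is within distance 20 of at most 41 sites over $P$. So $|\mathcal N_i^*|=O(N_i)$.

Marked sites of $\Sigma_i$ are within distance 20 of $\mathcal N_i$. An unmarked site of $\Sigma_i$ is within distance 1 of a zero $x$ of $\rho$ over $Y_i$. Follow a path of length at most 210 in $Y_i$ from $\pi(x)$ to $P$, keeping the level of $x$.

Consecutive sites on this walk have a common upper and a common lower neighbor. So if both are unmarked and the first is a zero, (7) makes the second a zero too. We therefore reach either a marked site or an unmarked zero over $P$, and the latter belongs to $\mathcal N_i^*$. The total distance is at most $1+420+20$.

It follows that $\mathcal N_i^*$ is 883-linked and that $\Sigma_i$ has diameter $O(N_i)$.

*Step 3: position.* Let $y_0+j_ie_1$ be the last column of $B_i$ on the positive ray. Since $B_i$ meets both rays, $j_i=O(N_i)$. The $j_i$ are distinct, so $B$ consists of $O(\sqrt N)$ of the $B_i$.

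The zero in column $y_0+(j_i+1)e_1$ belongs to $\Sigma_i$, and $h_B$ is constant along the ray from there until $B$ is met again. By (9), the level of this zero is either $0$ or the level of a site of some $\Sigma_{i'}$ with $j_{i'}>j_i$. Following this chain, we find that all sites of all the $\Sigma_i$ have level $O(N)$.

So each $\mathcal N_i^*$ comes within distance 20 of one of $O(N^2)$ prescribed sites. As $N^{O(\sqrt N)}=e^{O(N)}$, Lemma 2.1 gives $d^{O(N)}$ possibilities for $\bigcup\mathcal N_i^*$, and hence for its subset $\mathcal N$. This is (a).

If $y_0\in B$, all vertical broken edges over $y_0$ have level $O(N)$. If $y_0\notin B$, then $y_0$ is unmarked, and $h(y_0)=h_B(y_0)$ is either $0$ or the level of a site of some $\Sigma_i$. This gives (b). ∎

### 2.7 Shifts

Suppose $N\ge1$. Let $Y_0$ be the set of columns within distance 132 of $\pi(\mathcal N)$, so that $B\subseteq Y_0\subseteq Y$. Set
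$$T=\Lambda\cap\pi^{-1}(Y_0),\qquad a=|T\cap L|.$$
These depend only on $\mathcal N$. Let $\mathcal D_B$ be the set of decorations over $B$. Let $i(\sigma)$ be the number of inversions over $B$; this is also the number over $Y_0$, so it is a function of $\sigma|_T$.

We associate with $\omega$ the $2^a$ pairs $\omega'=(\sigma',\mathcal D')$ described as follows.

- Over each column $y\notin Y_0$, $\ \sigma'_x=\sigma_{x+h_B(y)e_d}$.
- Over $Y_0$, $\sigma'=\xi_0$, except that the spins on $T\cap L$ are arbitrary.
- $\mathcal D'$ consists of the members of $\mathcal D\setminus\mathcal D_B$, each translated by $-h_Be_d$. (The function $h_B$ is constant on the columns of such a decoration and their neighbors.)

We put $\nu(\omega,\omega')=2^{-a}$ for each of these pairs, and $\nu(\omega,\omega')=0$ otherwise.

**Proposition 2.8.** *Each such $\sigma'$ is a surface, $w(\omega')>0$, and*
$$\frac{w(\omega)}{w(\omega')}\le\theta^{i(\sigma)}\prod_{K\in\mathcal D_B}\bar z(K). \tag{11}$$
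*Moreover $\omega$ is determined by $\omega'$, $\mathcal N$, $\sigma|_T$, $\mathcal D_B$ and the values of $h_B$ off $Y_0$.*

*Proof.* Since $h_B=0$ off $Q_n$, $\sigma'$ is a configuration. By (9), $\sigma'=\eta$ off $L$ over $Y$. So by $(*)$, the sites of $V(\sigma')$ over columns within distance 149 of a given $B_i\subseteq B$ lie in a single component $U_i$ of $V(\sigma')$.

Assign to each $x\in V(\sigma)$ a component of $V(\sigma')$. Use $U_i$ if $\pi(x)$ is within distance 149 of $B_i\subseteq B$. Use the component of $x-h_B(\pi(x))e_d$ if $\pi(x)$ is at distance at least 149 from $B$. The two rules agree where both apply, adjacent sites receive the same component, and every component is used. As $V(\sigma)$ is connected, so is $V(\sigma')$.

There are no inversions of $\sigma'$ over $Y$. Away from $Y_0$ the shift is locally a translation, so $\operatorname{inv}(\sigma')=\operatorname{inv}(\sigma)-i(\sigma)$.

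A decoration that is actually moved lies over $Q_n$. Every cluster supported on it or on a vertical translate of it therefore lies in $\Lambda$, so its weight is unchanged. The weights of the unmoved members of $\mathcal D\setminus\mathcal D_B$ are also unchanged. This proves (11), and the last assertion is immediate from the construction. ∎

### 2.8 Isoperimetry

Given $\sigma$ and a profile $g$, call $z$ a *$g$-threat* to $x$ if either

- $\sigma_x=+$, $z$ is above $x$ and $g(z)\le0$; or
- $\sigma_x=-$, $z$ is below $x$ and $g(z)\ge0$.

**Lemma 2.9.** *Let $p$ be an end of a singular edge $e$ of $\rho=\rho_\sigma$. Then either at least $d^2/100$ singular edges lie within distance 4 of $p$, or some end of $e$ lies in $\Lambda$ and has at least $0.9d$ $\rho$-threats.*

*Proof.* Suppose the first alternative fails, and let $x$ be the lower end of $e$. For distinct $i,j,k$ consider the hexagon
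$$x,\quad x+e_i,\quad x+e_i-e_k,\quad x+e_i+e_j-e_k,\quad x+e_j-e_k,\quad x+e_j .$$
It alternates between two levels, so by (7) it has an even number of singular edges.

Say $q$ of the edges above $x$ are singular. There are $q(d-q)(d-2)$ of these hexagons in which the edge to $x+e_i$ is singular and the edge to $x+e_j$ is regular. Each has a singular edge not containing $x$. Such an edge determines $k$ and one of $i,j$, so it arises at most $d$ times. Hence $q(d-q)(d-2)<d^3/100$, and so $q<d/50$ or $q>49d/50$. The same holds for the number $q'$ of singular edges below the upper end of $e$.

Suppose $q,q'<d/50$, and let $i$ be the direction of $e$. For at least $d^2/2$ pairs $(j,k)$, both edges of the hexagon adjacent to $e$ are regular. One of its three remaining edges is then singular, and that edge determines $(j,k)$. This contradicts our assumption.

So by symmetry we may suppose $q>49d/50$. By Proposition 2.5, $x\in\Lambda$ and $\sigma_x=+$, and these $q$ edges lead to threats. ∎

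### 2.9 First approximation

A *jump* of $f:\mathbb Z^d\to\{-1,0,1\}$ is a triple $(x,i,j)$ with $f(x)\ne f(x+e_i-e_j)$.

**Lemma 2.10.** *Let $\mathcal N$ be a set of $N\ge1$ sites, and let $f_0$ be constant on each level. Let $\mathcal F$ be the set of $f:\mathbb Z^d\to\{-1,0,1\}$ that differ from $f_0$ at finitely many sites and have at most $sd^2$ jumps, each with both its sites within distance 21 of $\mathcal N$.*

*Then $\mathcal F$ can be partitioned into at most $e^N$ classes so that any two members of a class differ at no more than $16s+N$ sites, all within distance 130 of $\mathcal N$.*

*Proof.* Let $Z_0$ and $Z$ be the sets of sites within distance 21 and 130 of $\mathcal N$. Let $\mathcal G$ be the graph joining each $x$ to the sites $x+e_i-e_j$, $i\ne j$. Every $f\in\mathcal F$ is constant on the components of $\mathcal G-Z_0$, and equals $f_0$ on the infinite ones.

The component of a site $x\notin Z$ contains $x+\sum_{i\in A}(e_i-e_d)$ for every $A\subseteq\{1,\dots,d-1\}$ with $|A|\le51$. So it has at least $d^{50}$ sites. A site is determined by the lines through it in directions $e_1-e_d$ and $e_2-e_d$, so the component meets at least $d^{25}$ lines in one of these directions. If it is finite, it therefore sends at least $d^{25}$ edges to $Z_0$.

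At most $Nd^{24}$ edges of $\mathcal G$ meet $Z_0$, so there are at most $N/d$ such finite components. Thus there are at most $3^{N/d}$ possibilities for $f$ off $Z$.

Now let $Pf(x)=d^{-2}\sum_{i,j}f(x+e_i-e_j)$, and let $P_Z$ be the restriction of this symmetric matrix to $Z$. A walk of 134 steps returns to its start only if its $j$'s are a rearrangement of its $i$'s. So
$$\operatorname{tr}P_Z^{134}\le|Z|\,134!\,d^{-134}=O(Nd^{-3}).$$
Hence the eigenvectors of $P_Z$ with eigenvalue above $1/2$ span a space $E$ of dimension at most $N/d^2$.

The projections of the vectors $f|_Z$ onto $E$ have norm at most $\sqrt{Nd^{131}}$. By a volume bound, they can be partitioned into at most $d^{66\dim E}$ sets of diameter at most $\sqrt N$. We classify $f$ by this set and by its values off $Z$. There are at most $3^{N/d}d^{66N/d^2}\le e^N$ classes.

If $f,f'$ are in the same class, then $u=f-f'$ is supported on $Z$, and
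$$\langle u,(1-P_Z)u\rangle=\frac1{2d^2}\sum_{x,i,j}\big(u(x)-u(x+e_i-e_j)\big)^2\le8s .$$
So the part of $u$ orthogonal to $E$ has squared norm at most $16s$, and $\|u\|_2^2\le16s+N$. ∎

*Proof of Lemma 2.4.* Take a net of $\bar S$ containing the given site. It is 41-linked and, by (1), has $N\le k/d$ points. So there are $d^{O(k/d)}$ choices for it.

At a jump $(x,i,j)$ of $\mathbf 1_S$, one of the edges joining $x+e_i$ to $x$ and to $x+e_i-e_j$ is broken. So Lemma 2.10 applies with $f_0=0$ and $s=2k/d$. Within a class, $S$ is determined by a subset of size at most $33k/d$ of a set of size at most $d^{131}k/d$. There are $d^{O(k/d)}$ such subsets. ∎

We also apply Lemma 2.10 to $\rho^B$. Write $dt$ for its number of singular edges, and $N_1$ for the number of points of $\mathcal N$ that are ends of singular edges.

By (7), at each jump of $\rho^B$ one of the two sites is joined by a singular edge to their common upper or common lower neighbor. So there are at most $4d^2t$ jumps, and the lemma applies with $f_0=\eta$ and $s=4t$.

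The *type* of $\omega$ consists of $\mathcal N$, $t$, $N_1$ and the class of $\rho^B$. The type determines $h_B$ off $Y_0$. Since $dt\le d^{23}N$, Lemma 2.7(a) shows that
$$\text{there are }d^{O(N)}\text{ types with }|\mathcal N|=N. \tag{12}$$

### 2.10 Second approximation

**Lemma 2.11.** *There is an absolute $c_1\in(0,1/2]$ such that, if $\mathcal A$ is the set of restrictions $\sigma|_T$ arising from a given type, then*
$$\sum_{\mathcal A}\theta^{i(\sigma)}\le2^a\exp\big(O(N)-c_1\kappa N_1\big).$$

*Proof.* For each member of $\mathcal A$ fix an $\omega$ of the given type that produces it. In this proof we write $\rho$ for its $\rho^B$. Let $g_0$ be one of these profiles, fixed once and for all, and put $s=t+N$.

Let $Z$ and $Z^+$ be the sets of sites of $\Lambda$ within distance 130 and 131 of $\mathcal N$. All neighbors of $Z^+$ lie over $Y_0$. We use $\sigma$ only over $Y_0$, where it is determined by $\sigma|_T$. Let $\zeta(g)$ be the number of zeros of a profile $g$ in $T$. We have three facts.

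(i) $\rho$ fits $\sigma$ over $Y_0$, and differs from $g_0$ at no more than $64s$ sites, all in $Z$.

(ii) If $g$ agrees with $\rho$ off $Z^+$ and fits $\sigma$ on $Z^+$, then $I(g)+J(g)\ge dt$. Otherwise, changing $\rho_\sigma$ to $g$ on $Z^+$ would contradict the minimality of $\rho_\sigma$.

(iii) If $g$ agrees with $\rho$ off $Z^+$, then $\zeta(g)=a+(I(g)-J(g))/d$. This is (8), since $g$ has one zero in each column outside $Y_0$ and equals $\eta$ off $\Lambda$.

Let $c_0=10^{-6}/2$. Choose $\delta\in(0,1/200)$ with $201H(\delta)\le c_0/4$, where $H$ is the binary entropy with natural logarithms. Let $X$ be the set of sites lying on at least $\delta d$ inversions over $Y_0$. By Proposition 2.5(a), $X\subseteq Z$. Since $\delta d|X|\le2i(\sigma)$,
$$\theta^{i(\sigma)}\le e^{-\delta\kappa|X|}\,e^{-2\kappa i(\sigma)/d}. \tag{13}$$

**Sweeps.** Let $g$ be a profile agreeing with $\rho$ off $Z$. A *sweep* repeats the following step for as long as possible, making choices in some fixed order:

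> Choose $x\in Z^+\setminus X$ having at least $d/100$ $g$-threats, and set $g(z)=\sigma_x$ at each of these threats $z$ with $\sigma_z=\sigma_x$.

Only sites of $Z$ are changed. Indeed, if a threat $z$ is not in $Z$, then $g(z)=\rho(z)$ and the edge $xz$ is loose for $\rho$. So $z$ is within distance 20 of $\mathcal N$, and hence is not in $\Lambda$. As $z$ is adjacent to $\Lambda$, it is not in $L$, so $\sigma_z=\rho(z)=-\sigma_x$.

Since $x\notin X$, each step changes at least $d/200$ sites. No site is changed twice. So a sweep that changes $r$ sites has at most $200r/d$ steps.

The outcome is determined by the initial $g$, the set of chosen sites, their spins, and the fewer than $\delta d$ inversions at each. Using $|Z^+|\le Nd^{132}$, the number of outcomes with a given initial $g$ and a given $r$ is at most
$$\sum_{p\le200r/d}\binom{|Z^+|}p\big(2e^{H(\delta)d}\big)^p\le e^N\big(2d^{132}e^{H(\delta)d}\big)^{200r/d}\le e^{N+c_0r/4}. \tag{14}$$

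At the end of a sweep, call $x\in Z^+$ *settled* if one of the following holds:

- $x\in X$;
- at least $d/100$ sites above $x$ have $g\le0$;
- at least $d/100$ sites below $x$ have $g\ge0$.

If $x\notin X$, the second condition forces $\sigma_x=-$ and the third forces $\sigma_x=+$, because the sweep has stopped. So $X$, $\sigma|_X$ and $g$ determine $\sigma$ at all settled sites.

**Stage 1.** Sweep $g_0$, obtaining $g_1$ after $r_1$ changes. Each changed site was either a zero of $g_0$ or a site where $g_0\ne\rho$. Since $\zeta(g_0)\le a+t$,
$$\zeta(g_1)\le a+65s-r_1. \tag{15}$$

Let $W$ be the set of unsettled sites of $Z$ at which $g_1\ne0$. Each lies on more than $0.99d$ steep edges of $g_1$, and $J(g_1)\le dt+2dr_1$. So
$$|W|\le3t+5r_1. \tag{16}$$

We can also bound $N_1$ at this point. By Lemma 2.9, each point of $\mathcal N$ counted by $N_1$ has within distance 4 either $d^2/100$ singular edges, or a site of $X$, or $d/2$ sites at which $g_1\ne\rho$. (A site of $Z\setminus X$ has fewer than $d/100$ $g_1$-threats.) These balls are disjoint, and $g_1\ne\rho$ at no more than $64s+r_1$ sites. As $\kappa\le d$,
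$$\kappa N_1\le\kappa|X|+228(t+r_1)+128N. \tag{17}$$

If $r_1\ge10^4s$ we stop, and put $r_2=0$ and $g_2=g_1$.

**Stage 2.** If $r_1<10^4s$, let $g_1'$ equal $\sigma$ on the settled sites of $Z$, $0$ on the unsettled sites of $Z$, and $g_0$ elsewhere. This profile fits $\sigma$ over $Y_0$. By (15) and (16),
$$\zeta(g_1')\le a+10^5s .$$
Sweep $g_1'$, obtaining $g_2$ after $r_2$ changes. Each change removes a zero. Finally, form $g_3$ from $g_2$ by replacing each zero at a now settled site by the spin there.

**Analysis.** The *record* of $\sigma$ is $(X,\sigma|_X,g_1,g_2)$. We claim that, summing over the members of $\mathcal A$ with a given record,
$$\sum e^{-2\kappa i(\sigma)/d}\le2^{a+N}e^{-c_0(t+r_1+r_2)}. \tag{18}$$

Suppose first that we stopped after Stage 1. Then $\sigma|_T$ is determined by its values at the zeros of $g_1$ and by the set of sites of $W$ where $\sigma\ne g_1$. By (i), this set has at most $64s$ sites, and by (16), $|W|\le6r_1$. So the number of terms is at most
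$$2^{a+65s-r_1}\cdot60^{64s}(1+1/60)^{6r_1}\le2^ae^{-r_1/2}.$$
This gives (18), as $r_1\ge t$.

Otherwise, the record determines $g_3$, which fits $\sigma$ over $Y_0$. Write $I,J$ for its numbers of loose and steep edges, and put $t'=(I+J)/d$.

Every loose edge of $g_3$ is loose for $g_2$, which agrees with $\rho$ off $Z$. So it has an end in $Z$. Its other end is either in $Z^+$, or is outside $\Lambda$ and not a zero. The zeros of $g_3$ in $Z^+$ are unsettled, so each lies on fewer than $d/50$ loose edges.

Assign independent uniform spins to the zeros of $g_3$ in $T$. Each loose edge is then an inversion with probability at least $1/4$. Apply Lemma 2.2 with $D=d/50$ and one function for each loose edge, equal to $e^{-2\kappa/d}$ if the edge is an inversion and to 1 otherwise. With (iii), this bounds the left side of (18) by
$$2^{\zeta(g_3)}\Big(\tfrac34+\tfrac14e^{-\kappa/25}\Big)^{50I/d}\le2^{a+(I-J)/d}\,4^{-I/d}=2^{a-t'}.$$

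By (ii), $t'\ge t$. Also
$$a-t'\le\zeta(g_3)\le a+10^5s-r_2,$$
so $t'\ge r_2-10^5s$. Averaging these two bounds with weights $1-10^{-6}$ and $10^{-6}$, and using $r_1<10^4s$, gives
$$t'\ge10^{-6}(t+r_1+r_2)-N .$$
This proves (18).

Now take $c_1=\min\{\delta/2,\,c_0/500\}$. By (13) and (17),
$$\theta^{i(\sigma)}\le e^{N-c_1\kappa N_1}\;e^{-\delta\kappa|X|/2}\;e^{c_0(t+r_1)/2}\;e^{-2\kappa i(\sigma)/d}.$$
We sum first within a record, using (18). We then sum over $g_1$ and $g_2$, using (14); the resulting series in $r_1$ and $r_2$ are geometric. Finally we sum over $X$ and $\sigma|_X$, using
$$(1+2e^{-\delta\kappa/2})^{|Z|}\le e^N .$$
The total is $2^a\exp(O(N)-c_1\kappa N_1)$. ∎

### 2.11 Finally

Fix $\omega'$ and a type. By Proposition 2.8, an $\omega$ of this type with $\nu(\omega,\omega')>0$ is determined by $\sigma|_T$ and $\mathcal D_B$.

A point of $\mathcal N$ that is not an end of a singular edge lies in a decoration or is one of the $|\mathcal Y|$ extra marked sites. So
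$$\sum_{K\in\mathcal D_B}\|K\|\ge N-N_1-|\mathcal Y| .$$
All members of $\mathcal D_B$ lie among the at most $Nd^{21}$ sites within distance 20 of $\mathcal N$. By (6), therefore,
$$\sum_{\mathcal D_B}\prod_{K\in\mathcal D_B}\bar z(K)\le e^{N-\kappa(N-N_1-|\mathcal Y|)/2}.$$

Combining this with (11) and Lemma 2.11, the type contributes at most $\exp(O(N)+\kappa|\mathcal Y|-c_1\kappa N)$ to (10); the factor $2^a$ cancels against $\nu$. By (12), the left side of (10) is at most
$$e^{\kappa|\mathcal Y|}\sum_{N\ge s}d^{O(N)}e^{-c_1\kappa N}\le e^{\kappa|\mathcal Y|-c_1\kappa s/4},$$
since $\kappa\ge C\log d$. This completes the proofs of Proposition 2.6 and Theorem 1.1. ∎

## 3 Proof of Theorem 1.2

From now on $\beta<\infty$, and constants may depend on $d$ and $\beta$.

### 3.1 To prove

For $u\in\mathbb R^{d-1}$, let $\xi_u$ be $+$ where $\ell(x)\ge u\cdot\pi(x)$ and $-$ elsewhere. Let $D_{k,H}=\{x:\pi(x)\in Q_k,\ |\ell(x)|\le H\}$. We use the standard facts [MMR] that
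$$F(u)=-\lim_{k\to\infty}\lim_{H\to\infty}\frac1{|Q_k|}\log\frac{Z^{\xi_u}_{D_{k,H}}}{Z^+_{D_{k,H}}}$$
exists and equals $\tau(1-u_1,\dots,1-u_{d-1},1)$. Here $\tau$ is $\beta$ times the surface tension, extended by homogeneity. It is convex and invariant under permutations of the coordinates.

The Wulff crystal is $\{z:z\cdot v\le\tau(v)\ \forall v\}$, and its face with normal $(1,\dots,1)$ is the subdifferential of $\tau$ at that point. We will show that there is $c_2>0$ such that, for $\varepsilon=1/q$ with $q$ a positive integer,
$$F(\varepsilon e_1)+F(-\varepsilon e_1)-2F(0)\ge c_2\varepsilon. \tag{19}$$

The face then contains more than one point. Its directions span a nonzero permutation-invariant subspace of $(1,\dots,1)^\perp$. That space is irreducible under permutations, so the face has dimension $d-1$, and the theorem follows.

Let $n$ be a large multiple of $4q$, and set
$$y_0=0,\qquad\mathcal Y=\{y\in Q_{n/2}:y_1=0\},\qquad R=\{x:\pi(x)\in\mathcal Y,\ 1\le\ell(x)\le\varepsilon n/4\}.$$
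Let $A$ be the event that at least a quarter of the spins in $R$ are minus. We bound its probability from both sides.

### 3.2 Upper bound

Suppose $x\in R$ and $\sigma^\circ_x=-$. Consider the zigzag path
$$x,\quad x-e_d,\quad x-e_d+e_1,\quad x-2e_d+e_1,\quad\dots$$
Along it, read $\mathbf 1[\rho^B=1]$ at the sites of level $\ell(x)$, and $\mathbf 1[\rho^B\ge0]$ at the others. This sequence starts at 0 and is eventually 1. So by (7) the path contains a singular edge of $\rho^B$.

The paths for different $x\in R$ are edge-disjoint, and $\rho^B$ has at most $d^{23}N$ singular edges. By Proposition 2.6, the probability that $\sigma^\circ$ is minus on an eighth of $R$ is at most $\exp(\kappa|\mathcal Y|-\Omega(|R|))$.

The sites of $R$ lie on distinct lines in direction $e_1$, so $|S\cap R|\le|\partial S|$ for every polymer $S$. With $\lambda=\kappa/d$, (3) and (2) give
$$\mathbb E\exp\Big(\lambda\sum_{\text{bubbles }S}|S\cap R|\Big)\le\exp\Big(\sum_Sw(S)\,\lambda|S\cap R|\,e^{\lambda|\partial S|}\Big)\le\exp(\lambda e^{-\kappa}|R|).$$
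So bubbles cover an eighth of $R$ with probability at most $e^{-\lambda|R|/16}$.

Since $|R|=\Theta(\varepsilon|Q_n|)$ and $|\mathcal Y|=o(|Q_n|)$, there is $c_3>0$, independent of $\varepsilon$, with
$$\mu_n(A)\le\exp\big(-(c_3\varepsilon-o(1))|Q_n|\big). \tag{20}$$

### 3.3 Lower bound

This is the usual gluing argument from the Wulff construction (cf. [CP]). Let $\mathbf P_D$ be the wired random-cluster measure on the edges meeting $D$, with cluster weight 2 and edge parameter $1-e^{-2\beta}$. We use the following facts; see [Gr].

- Let $\mathcal C_D^\xi$ be the event that no open path joins boundary sites of opposite $\xi$-sign. Then $Z^\xi_D/Z^+_D=\mathbf P_D(\mathcal C_D^\xi)$.
- The Ising measure is obtained by conditioning on $\mathcal C_D^\xi$, giving the clusters that meet the boundary their boundary sign, and giving the other clusters independent uniform signs.
- Decreasing events are positively correlated. A decreasing event on the edges meeting $D'\subseteq D$ is at least as likely under $\mathbf P_D$ as under $\mathbf P_{D'}$. Each edge is closed with probability at least $e^{-2\beta}$.

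Let $f(y)=\varepsilon\max\{n-\|y\|_\infty,0\}$. Let $\xi$ be $+$ where $\ell(x)\ge f(\pi(x))$ and $-$ elsewhere. For large $m$, $\xi=\xi_0$ off $\Lambda_m$.

Fix a large $k$ with $q\mid2k+2$, and then a large $H$. A *cell* is a translate of $D_{k,H}$ centered at a point of the graph $\{\ell=f\circ\pi\}$ over some $y\in(2k+2)\mathbb Z^{d-1}$, where $y+Q_{k+1}\subseteq Q_n$ and $f$ is affine on $y+Q_{k+1}$. Distinct cells are nonadjacent. On a cell and its boundary, $\xi$ is a translate of some $\xi_{\pm\varepsilon e_i}$, and by symmetry these slopes occur equally often. For large $n$, only $O(|Q_n|/k)$ edges of $\partial\xi$ meet $\Lambda_m$ but no cell.

Let $\mathcal E$ be the event that these edges are closed and that $\mathcal C^\xi_D$ holds for every cell $D$. Then
$$\mathbf P_{\Lambda_m}(\mathcal E)\ge\exp\Big(-\Big(\frac{F(\varepsilon e_1)+F(-\varepsilon e_1)}2+o(1)\Big)|Q_n|\Big),$$
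where $o(1)$ tends to zero when we let $n\to\infty$ and then $k\to\infty$.

On $\mathcal E$, no open path joins two sites outside the cells that have opposite $\xi$-sign. In particular $\mathcal C^{\xi_0}_{\Lambda_m}$ holds. For large $n$ the sites of $R$ are outside the cells and have $\xi=-$, so none of them is joined to the plus boundary. Given the edge configuration, each is therefore minus with probability at least $1/2$, and $A$ has probability at least $1/3$. Hence
$$\mu_{n,m}(A)\ge\frac{\mathbf P_{\Lambda_m}(\mathcal E)}{3\,\mathbf P_{\Lambda_m}(\mathcal C^{\xi_0}_{\Lambda_m})}.$$

The sets $\Lambda_m$ and $D_{n,m}$ differ in $O(n^{d-2})$ sites. So for large $m$ the denominator is $\exp(-(F(0)+o(1))|Q_n|)$. Comparing with (20) gives (19), with $c_2=2c_3$. ∎

## References

[AGP] A. Adhikari, R. Gheissari and R. Peled, On the rigidity of sloped height functions in $d\ge3$ and non-crossing surfaces, arXiv:2609.01499.

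[BB] P. Balister and B. Bollobás, Counting regions with bounded surface area, *Comm. Math. Phys.* 273 (2007).

[vB] H. van Beijeren, Interface sharpness in the Ising system, *Comm. Math. Phys.* 40 (1975).

[BEF] J. Bricmont, A. El Mellouki and J. Fröhlich, Random surfaces in statistical mechanics: roughening, rounding, wetting, *J. Stat. Phys.* 42 (1986).

[CP] R. Cerf and Á. Pisztora, On the Wulff crystal in the Ising model, *Ann. Probab.* 28 (2000).

[Co] L. Coquille, Examples of DLR states which are not weak limits of finite volume Gibbs measures with deterministic boundary conditions, arXiv:1411.3265.

[Do] R. L. Dobrushin, Gibbs state describing coexistence of phases for a three-dimensional Ising model, *Theory Probab. Appl.* 17 (1972).

[DKS] R. Dobrushin, R. Kotecký and S. Shlosman, *Wulff Construction: A Global Shape from Local Interaction*, AMS, 1992.

[FS] O. Feldheim and Y. Spinka, Long-range order in the 3-state antiferromagnetic Potts model in high dimensions, *J. Eur. Math. Soc.* 21 (2019).

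[Fi] H. Finner, A generalization of Hölder's inequality and some probability inequalities, *Ann. Probab.* 20 (1992).

[FV] S. Friedli and Y. Velenik, *Statistical Mechanics of Lattice Systems*, Cambridge, 2017.

[GK] D. Galvin and J. Kahn, On phase transition in the hard-core model on $\mathbb Z^d$, *Combin. Probab. Comput.* 13 (2004).

[Gr] G. Grimmett, *The Random-Cluster Model*, Springer, 2006.

[HP] D. Hadas and R. Peled, On the critical fugacity of the hard-core model on regular bipartite graphs, arXiv:2603.27144.

[JL] J. Jiang and S. Lang, No roughening transition for the Ising model on $\mathbb Z^d$ with $d\ge4$, arXiv:2611.27805.

[Ke] R. Kenyon, Height fluctuations in the honeycomb dimer model, *Comm. Math. Phys.* 281 (2008).

[KW] D. Kleitman and K. Winston, On the number of graphs without 4-cycles, *Discrete Math.* 41 (1982).

[KP] R. Kotecký and D. Preiss, Cluster expansion for abstract polymer models, *Comm. Math. Phys.* 103 (1986).

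[La] P. Lammers, A generalisation of the honeycomb dimer model to higher dimensions, arXiv:1905.13216.

[LO] P. Lammers and S. Ott, Delocalisation and absolute-value-FKG in the solid-on-solid model, arXiv:2101.05139.

[LL] B. Laslier and E. Lubetzky, GFF for 3D Ising interfaces in three moves of Tetris, arXiv:2611.16943.

[LM] J. Lebowitz and A. Mazel, Improved Peierls argument for high-dimensional Ising models, *J. Stat. Phys.* 90 (1998).

[LMN] J. Linde, C. Moore and M. Nordahl, An $n$-dimensional generalization of the rhombus tiling, *DMTCS Proceedings* AA (2001).

[MM] A. Messager and S. Miracle-Solé, Correlation functions and boundary conditions in the Ising ferromagnet, *J. Stat. Phys.* 17 (1977).

[MMR] A. Messager, S. Miracle-Solé and J. Ruiz, Convexity properties of the surface tension and equilibrium crystals, *J. Stat. Phys.* 67 (1992).

[Pe] R. Peled, High-dimensional Lipschitz functions are typically flat, *Ann. Probab.* 45 (2017).

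[PS] R. Peled and Y. Spinka, Rigidity of proper colorings of $\mathbb Z^d$, *Invent. Math.* 232 (2023).

[Sa] A. A. Sapozhenko, On the number of connected subsets with given cardinality of the boundary in bipartite graphs (in Russian), *Metody Diskret. Analiz.* 45 (1987).

[Sh] S. Sheffield, *Random Surfaces*, Astérisque 304 (2005).
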